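\documentclass[reqno, 11pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[text={33pc,605pt},centering]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\md}{\mathrm{d}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\mean}{\mathbb{E}}
\DeclareMathOperator{\prob}{\mathbb{P}}
\DeclareMathOperator{\Mean}{\mathrm{E}}
\DeclareMathOperator{\Prob}{\mathrm{P}}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Sharp moment conditions for gradient estimates in the RCM]{Sharp moment conditions for gradient estimates of the heat kernel among time-dependent random conductances}
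\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the random walk on $\Z^d$ among stationary, time-dependent conductances that are bounded neither from above nor from below. For integrable conductances bounded away from zero, Deuschel, Kumagai and Slowik proved annealed estimates on the first and second space derivatives of the heat kernel. We replace the lower bound by a negative moment of order $q\ge1$ and find the smallest possible $q$ for each estimate in every dimension. Apart from the $\ell^1$-estimate, no positive moment is needed. The $L^2$-estimates and the estimate on the second derivative acquire a natural weight, and without it they fail under every integrability condition on the inverse conductances. The same method gives the quenched invariance principle, in every dimension, for ergodic conductances that are integrable and have integrable inverses. We also obtain annealed local limit theorems under optimal negative moments.
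\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The gradient of the heat kernel of a divergence-form operator with rough coefficients need not decay at the Gaussian rate. Delmotte and Deuschel \cite{DD05} showed that this rate is restored by averaging over a stationary, uniformly elliptic environment. Using the entropy method of \cite{BDKY15}, Deuschel, Kumagai and Slowik \cite{DKS} extended the on-diagonal part of this result to time-dependent conductances with a finite first moment. They keep the uniform lower bound, which gives them Nash's inequality. Without it the walk can be trapped, and less is known. Under moment conditions there are upper bounds on the kernel itself \cite{MO16, BS22, ACSY26}, an annealed local limit theorem \cite{AT21} and, for static conductances, gradient bounds with a loss in the exponent \cite{AN19}. All of these require more than a first positive moment, and the annealed results require negative moments of high order.

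In this paper we determine which negative moments the gradient estimates need. The main observation is that Nash's argument can be arranged so that the inverse conductances are only averaged against the law of the walk, and never over a ball. Such averages are controlled by the environment seen from the particle, whose stationarity costs no integrability. The resulting bounds are quenched, and they are strong enough to give the quenched invariance principle under first moments alone.

\subsection{The model}
Let $d\ge1$, let $|\cdot|$ be the $\ell^1$-norm, and let $E_d$ be the set of non-oriented nearest neighbour edges of $\Z^d$. An environment is a family $\omega=\{\omega_t(x,y):\{x,y\}\in E_d,\,t\in\R\}$ of positive numbers that is measurable and locally integrable in $t$. We set
\[
 (\tau_{s,z}\omega)_t(x,y):=\omega_{t+s}(x+z,y+z),\qquad \tilde\omega_t:=\omega_{-t},
\]
\[
 \mu_t(x):=\sum_{y\sim x}\omega_t(x,y),\qquad \nu_t(x):=\sum_{y\sim x}\omega_t(x,y)^{-1}.
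\]
The following assumption is in force throughout.
\begin{assumption}\label{ass:law}
$(\Omega,\mathcal F,\prob)$ is a probability space of environments. The shifts $\tau_{s,z}$, $(s,z)\in\R\times\Z^d$, preserve $\prob$, and $(s,\omega)\mapsto\tau_{s,z}\omega$ is jointly measurable.
\end{assumption}
Ergodicity always refers to the full group of time-space shifts. Moment conditions are expressed through
\[
 \bar\mu:=\mean[\mu_0(0)],\qquad \bar\nu_q:=\mean[\nu_0(0)^q],\quad q\ge1 .
\]
Under $\Prob^\omega_{s,x}$, let $X$ be the walk started in $x$ at time $s$ with generator
\[
 \cL_tf(x):=\sum_{y\sim x}\omega_t(x,y)\bigl(f(y)-f(x)\bigr),
\]
killed if it explodes. We write $p_{s,t}(x,y)=p^\omega_{s,t}(x,y):=\Prob^\omega_{s,x}[X_t=y]$ and $\bar p_{s,t}:=\mean[p_{s,t}]$. The kernel $p$ is the increasing limit of the kernels $p^B$ of the walk killed on leaving a finite set $B$. The latter solve the forward equation in $B$ with Dirichlet boundary condition. The kernel $p$ satisfies the Chapman--Kolmogorov equation and
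\begin{equation}\label{eq:sym}
 p^{\tau_{h,z}\omega}_{s,t}(x,y)=p^\omega_{s+h,t+h}(x+z,y+z),\qquad
 p^\omega_{s,t}(x,y)=p^{\tilde\omega}_{-t,-s}(y,x),
\end{equation}
cf.\ \cite[Appendix A]{DKS}. Thus $p_{s,t}$ is substochastic in both variables, and it acts as a contraction on every $\ell^r(\Z^d)$. The law of $\tilde\omega$ inherits each of our hypotheses from $\prob$.

If $\bar\mu<\infty$, then $X$ does not explode, $\prob$-a.s.\ \cite[Lemma 4.1]{ACDS18}. If moreover $\prob$ is ergodic, then the process $(\tau_{t,X_t}\omega)_{t\ge0}$ is stationary and ergodic under the annealed law \cite[Lemma 1.3]{DKS}. In that case, for $f\in L^1(\prob)$ and $\prob$-a.e.\ $\omega$,
\begin{equation}\label{eq:birkhoff}
 \lim_{t\to\infty}\frac1t\int_0^tf(\tau_{s,X_s}\omega)\,\md s=\mean[f]\qquad\Prob^\omega_{0,0}\text{-a.s.}
\end{equation}

\subsection{Main results}
For a unit vector $e\in\Z^d$ let $\nabla_ef(x):=f(x+e)-f(x)$. For a kernel, $\nabla^1_e$ and $\nabla^2_e$ act on the first and the second variable. We also use the \emph{weighted derivatives}
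\begin{align*}
 \D^1_e\,p_{s,t}(x,y)&:=\omega_s(x,x+e)^{1/2}\,\nabla^1_e\,p_{s,t}(x,y),\\
 \D^2_e\,p_{s,t}(x,y)&:=\omega_t(y,y+e)^{1/2}\,\nabla^2_e\,p_{s,t}(x,y).
\end{align*}

\begin{theorem}[Gradient estimates]\label{thm:grad}
Let $d\ge1$ and $q\ge1$, and suppose that $\bar\nu_q<\infty$. The following hold for all $t>0$, $x,y\in\Z^d$, $j\in\{1,2\}$ and unit vectors $e,e'$, with $C=C(d,q,r,\bar\nu_q)$.
\begin{enumerate}[(i)]
\item If $1\le r\le2$ and $q\ge rd/2$, then
\begin{equation}\label{eq:pw}
 \mean\bigl[|\D^j_e\,p_{0,t}(x,y)|^r\bigr]^{1/r}\le C\,t^{-(d+1)/2}.
\end{equation}
If $1\le r<2$ and $q\ge\frac{r(d+1)}2\vee\frac r{2-r}$, then
\begin{equation}\label{eq:pu}
 \mean\bigl[|\nabla^j_e\,p_{0,t}(x,y)|^r\bigr]^{1/r}\le C\,t^{-(d+1)/2}.
\end{equation}
\item If $q\ge d/2$, then
\begin{equation}\label{eq:sw}
 \sum_{z\in\Z^d}\mean\bigl[|\D^j_e\,p_{0,t}(x,z)|^2\bigr]\le C\,t^{-(d+2)/2}.
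\end{equation}
If $1<r<2$ and $q\ge\frac{r+d(r-1)}2\vee\frac r{2-r}$, then
\begin{equation}\label{eq:su}
 \sum_{z\in\Z^d}\mean\bigl[|\nabla^j_e\,p_{0,t}(x,z)|^r\bigr]\le C\,t^{-(r+d(r-1))/2}.
\end{equation}
If $\bar\mu<\infty$, then \eqref{eq:su} also holds for $r=1$ and every $q\ge1$, with $C$ depending on $\bar\mu$ as well.
\item If $q\ge d/2$, then
\begin{equation}\label{eq:mixed}
 \mean\bigl[|\D^1_e\D^2_{e'}\,p_{0,t}(x,y)|\bigr]\le C\,t^{-(d+2)/2}.
\end{equation}
\end{enumerate}
\end{theorem}

When the conductances are bounded away from zero, every $\bar\nu_q$ is finite and the weights can be dropped. Hence Theorem~\ref{thm:grad} contains \cite[Theorem 1.6]{DKS}. It also removes the first moment assumed there from all estimates but the one in $\ell^1$. We do not know whether $\bar\mu<\infty$ is needed in that case. The conditions on $q$ and the weights are needed.

\begin{theorem}[Optimality]\label{thm:opt}
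Let $d\ge1$.
\begin{enumerate}[(i)]
\item Fix one of the estimates \eqref{eq:pw}--\eqref{eq:mixed}, and $r$ in its range. If $q\ge1$ violates the condition stated for it, then the estimate fails for some ergodic law with $\bar\mu+\bar\nu_q<\infty$.
\item For every non-decreasing $\Psi\colon(0,\infty)\to(0,\infty)$ there is an ergodic law with $\bar\mu<\infty$ and $\mean[\Psi(1/\omega_0(0,e))]<\infty$ for all $e$, such that \eqref{eq:pu} and \eqref{eq:su} fail for every $r\ge2$, and
\[
 \limsup_{t\to\infty}\,t^{(d+2)/2}\,\bigl|\nabla^2_{-e_1}\nabla^2_{e_1}\bar p_{0,t}(0,0)\bigr|=\infty .
\]
\end{enumerate}
\end{theorem}

We turn to limit theorems. Set $X^{(n)}_t:=n^{-1}X_{tn^2}$.

\begin{theorem}[Quenched FCLT]\label{thm:qip}
Let $d\ge1$. Suppose that $\prob$ is ergodic and $\bar\mu+\bar\nu_1<\infty$. There is a deterministic, non-degenerate covariance matrix $\Sigma^2$ such that the following hold for $\prob$-a.e.\ $\omega$.
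\begin{enumerate}[(i)]
\item Under $\Prob^\omega_{0,0}$, the process $X^{(n)}$ converges in law, in the Skorokhod topology, to a Brownian motion with covariance matrix $\Sigma^2$.
\item With $k_t$ the density of $\mathcal N(0,t\Sigma^2)$,
\[
 \lim_{t\to\infty}\sum_{y\in\Z^d}\bigl|p^\omega_{0,t}(0,y)-k_t(y)\bigr|=0.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
To our knowledge, (i) was open even for static conductances when $d\ge3$; see \cite{Bi11} for the problem and \cite{To26} for a recent account. Under first moments it was known for static conductances in $d\le2$ \cite{Bi11} and for time-dependent ones in $d=1$ \cite{Bi19}. An analogue for diffusions in a periodic potential is in \cite{BM15}. For static conductances in $d\ge3$, positive and negative moments of orders $p,q>1$ were required, with $1/p+1/q<2/d$ in \cite{ADS15} and $1/p+1/q<2/(d-1)$ in \cite{BS20}. The time-dependent result of \cite{ACDS18} needs a stronger condition. Moments of order less than one do not suffice \cite{BBT16}. The convergence in (ii) cannot be improved to a uniform quenched local limit theorem, see \cite[Proposition 1.5]{DF20}.
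\end{remark}

\begin{theorem}[Annealed local CLT]\label{thm:llt}
Suppose that $\prob$ is ergodic and $\bar\mu+\bar\nu_q<\infty$ for some $q\ge1$.
\begin{enumerate}[(i)]
\item If $r\ge1$ and $q\ge rd/2$, then
\[
 \lim_{t\to\infty}\,t^{d/2}\sup_{y\in\Z^d}\mean\bigl[|p_{0,t}(0,y)-k_t(y)|^r\bigr]^{1/r}=0.
\]
\item If $q\ge(d+1)/2$, then for every unit vector $e$,
\[
 \lim_{t\to\infty}\,t^{(d+1)/2}\sup_{y\in\Z^d}\bigl|\nabla^2_e\,\bar p_{0,t}(0,y)-\partial_ek_t(y)\bigr|=0.
\]
\end{enumerate}
Each statement is false in general if $q\ge1$ is below the stated threshold.
\end{theorem}

\begin{remark}
This removes the lower bound on the conductances from \cite[Theorem 1.13]{DKS}. It also removes Assumption 1.8 of \cite{DKS}, which is used there for uniformity in time, and it extends the $L^2$-convergence of \cite[Corollary 3.2]{DKS} from static to time-dependent conductances.
\end{remark}

\subsection{Structure of the paper}
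Section~\ref{sec:grad} contains the quenched on-diagonal and entropy estimates, followed by the proof of Theorem~\ref{thm:grad}. The limit theorems are proved in Section~\ref{sec:clt}, and the counterexamples are given in Section~\ref{sec:opt}. Appendix~\ref{app:corr} supplies the facts about the corrector that we use.

The letters $c,C$ denote positive non-random constants, and $C^\omega$ denotes an a.s.\ finite random constant. They may change from line to line and never depend on time. We write $\|\cdot\|_r$ for $\ell^r$-norms on vertices or edges.

\section{Estimates for the heat kernel and its space-derivatives}\label{sec:grad}

\subsection{On-diagonal estimates}
Set
\[
 u_t(x):=p_{0,t}(0,x),\qquad v_t(x):=p_{-t,0}(x,0).
\]
By \eqref{eq:sym}, $v_t$ is the function $u_t$ of the environment $\tilde\omega$. The norms $\|u_t\|_r$ and $\|v_t\|_r$ are non-increasing in $t$.

\begin{lemma}\label{lem:av}
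For $0\le f\in L^1(\prob)$ let
\[
 \mathcal A_tf(\omega):=\frac1t\int_0^t\sum_xu_s(x)f(\tau_{s,x}\omega)\,\md s .
\]
Then $\mean[\mathcal A_tf]\le\mean[f]$, the family $(\mathcal A_tf)_{t>0}$ is uniformly integrable, and $\sup_{t\ge1}\mathcal A_tf<\infty$ a.s.
\end{lemma}
\begin{proof}
The operators $\mathcal P_sf:=\sum_xu_s(x)\,f\circ\tau_{s,x}$ form a positive semigroup with $\mathcal P_s1\le1$. By stationarity, $\mean[\mathcal P_sf]=\mean[f\sum_xv_s(-x)]\le\mean[f]$. This gives the first claim. The second follows from $\mathcal A_tf\le\lambda+\mathcal A_t(f-\lambda)_+$. For $t\ge1$ and $n=\lceil t\rceil$ we have $\mathcal A_tf\le\frac2n\sum_{k<n}\mathcal P_1^k\mathcal A_1f$. The third claim therefore follows from Hopf's maximal inequality for positive $L^1$--$L^\infty$ contractions \cite[Chapter 1]{Kr85}.
\end{proof}

Given $q\ge1$, define
\[
 A_s:=\sum_xu_s(x)\,\nu_s(x)^q,\qquad N_t:=\Bigl(\frac1t\int_0^tA_s\,\md s\Bigr)^{1/q},
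\]
and let $\tilde N_t$ be the same quantity for $\tilde\omega$. Then $N_t\le2N_{2t}$, and Lemma~\ref{lem:av} applies to $N_t^q$ if $\bar\nu_q<\infty$. In particular,
\begin{equation}\label{eq:N}
 \mean[N_t^\alpha]\vee\mean[\tilde N_t^\alpha]\le\bar\nu_q^{\,\alpha/q},\qquad 0<\alpha\le q .
\end{equation}

For $f\colon\Z^d\to[0,\infty)$, let $|\nabla f|$ and $\hat f$ be the functions on $E_d$ whose values on $\{x,y\}$ are $|f(x)-f(y)|$ and $f(x)+f(y)$. For $r\ge1$ put
\[
 \cE^{(r)}_s(f):=\sum_{E_d}\omega_s\,|\nabla f|^2\hat f^{\,r-2},\qquad\cE_s:=\cE^{(2)}_s,
\]
where edges with $\hat f=0$ are omitted. For $r>1$ and $a,b\ge0$ we have $(a-b)(a^{r-1}-b^{r-1})\ge c(a-b)^2(a+b)^{r-2}$. So for finite $B\ni0$, the forward equation shows that $f_s:=p^B_{0,s}(0,\cdot)$ satisfies
\begin{equation}\label{eq:diss}
 -\frac{\md}{\md s}\|f_s\|_r^r\ge c\,\cE^{(r)}_s(f_s)\qquad\text{for a.e. }s>0.
\end{equation}
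Integrating and letting $B\uparrow\Z^d$, we obtain from Fatou's lemma
\begin{equation}\label{eq:energy}
 \int_t^{2t}\cE^{(r)}_s(u_s)\,\md s\le C\,\|u_t\|_r^r,\qquad r>1.
\end{equation}

The next proposition is the key estimate. It holds for every environment.

\begin{prop}\label{prop:nash}
Let $q\ge1$. Suppose either that $1<r<\infty$ and $q\ge\frac d2(1-\frac1r)$, or that $r=\infty$ and $q>\frac d2$. Then there is $C=C(d,q,r)$ such that, for all $\omega$ and $t>0$,
\begin{equation}\label{eq:nash}
 \|u_t\|_r\le C\,(N_t/t)^{\frac d2(1-\frac1r)} .
\end{equation}
\end{prop}
\begin{proof}
We may assume $N_t<\infty$. Let $\theta(t):=\int_0^tA_s^{-1/q}\,\md s$. This is finite, because $A_s^{-1/q}\le u_s(0)^{-1/q}\omega_s(0,e_1)$ and $u_s(0)\ge\exp(-\int_0^s\mu_{s'}(0)\,\md s')$. Jensen's inequality gives $\theta(t)\ge t/N_t$. With $f_s$ as in \eqref{eq:diss}, it thus suffices to show, uniformly in $B$, that
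\begin{equation}\label{eq:clock}
 \|f_t\|_r\le C\,\theta(t)^{-\frac d2(1-\frac1r)} .
\end{equation}

\emph{Step 1: $r<\infty$.} Write $f=f_s$ and $F=\|f\|_r^r$, and set
\[
 \gamma:=\frac1q+r\Bigl(1-\frac1q\Bigr),\qquad\beta:=\frac{r+\gamma}2=r-\frac{r-1}{2q}>1 .
\]
We have $|\nabla f^\beta|\le\beta|\nabla f|\hat f^{\,\beta-1}$ and $f\le u_s$. By the Cauchy--Schwarz and H\"older inequalities,
\begin{equation}\label{eq:upper}
 \|\nabla f^\beta\|_1^2\le C\,\cE^{(r)}_s(f)\sum_x\nu_s(x)f(x)^\gamma\le C\,\cE^{(r)}_s(f)\,A_s^{1/q}F^{1-1/q}.
\end{equation}
Let $b:=\beta d/(d-1)$, with $b=\infty$ if $d=1$. The condition on $q$ says exactly that $b\ge r$. Since $\|f\|_1\le1$, interpolation gives $\|f\|_r^{1-1/b}\le\|f\|_b^{1-1/r}$. Hence, by the $\ell^1$-Sobolev inequality on $\Z^d$,
\[
 \|\nabla f^\beta\|_1\ge c\,\|f\|_b^\beta\ge c\,F^{\frac{\beta-1+1/d}{r-1}}=c\,F^{1-\frac1{2q}+\frac1{d(r-1)}} .
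\]
Combining this with \eqref{eq:diss} and \eqref{eq:upper}, we find
\[
 -F'\ge c\,A_s^{-1/q}F^{1+\frac2{d(r-1)}}.
\]
Integration yields $F(t)^{-2/(d(r-1))}\ge c\,\theta(t)$, which is \eqref{eq:clock}.

\emph{Step 2: $r=\infty$.} We run a De Giorgi iteration with time measured by $\theta$. Let $\kappa:=\frac1d-\frac1{2q}>0$ and $\sigma:=\frac{2q}{q+1}\in[1,2)$. Suppose that $w\ge0$ has finite support $S\subset\{u_s>\lambda\}$. The Sobolev and H\"older inequalities give $\|w\|_2\le C|S|^\kappa\|\nabla w\|_\sigma$; for $d=1$ use $\|w\|_\infty\le\|\nabla w\|_1$. The sum of $\omega_s^{-q}$ over the edges meeting $S$ is at most $A_s/\lambda$. By H\"older's inequality, therefore,
\begin{equation}\label{eq:fk}
 \|w\|_2^2\le C\,|S|^{2\kappa}(A_s/\lambda)^{1/q}\,\cE_s(w).
\end{equation}
Let $\Theta:=\theta(t)$ and choose $t_j\le t$ with $\theta(t_j)=(1-2^{-j-1})\Theta$. Set
\[
 w_{j,s}:=\bigl(f_s-(2-2^{-j})\lambda\bigr)_+,\qquad Y_j:=\lambda^{-1}\|w_{j,t_j}\|_2^2,\qquad j\ge0.
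\]
The forward equation gives $\frac{\md}{\md s}\|w_{j,s}\|_2^2\le-2\cE_s(w_{j,s})$. Thus, for $s\in[t_j,t_{j+1}]$, the support of $w_{j+1,s}$ has at most $4^{j+1}Y_j/\lambda$ points, and $\|w_{j+1,s}\|_2^2\ge\lambda Y_{j+1}$. Moreover, $\int_{t_j}^{t_{j+1}}\cE_s(w_{j+1,s})\,\md s\le\lambda Y_j$. Apply \eqref{eq:fk} to $w_{j+1,s}$, multiply by $A_s^{-1/q}$ and integrate over $[t_j,t_{j+1}]$. As $2\kappa+1/q=2/d$, we get
\[
 Y_{j+1}\le C\,2^{(1+4\kappa)j}\,(\Theta\lambda^{2/d})^{-1}\,Y_j^{1+2\kappa}.
\]
Step 1 with $r=2$ gives $Y_0\le C\lambda^{-1}\Theta^{-d/2}$. If $\lambda=C_*\Theta^{-d/2}$ with $C_*=C_*(d,q)$ large, induction shows that $Y_j\le2^{-(1+4\kappa)j/(2\kappa)}$. Since $\|(f_t-2\lambda)_+\|_2^2\le\lambda Y_j$ for all $j$, we conclude that $f_t\le2\lambda$.
\end{proof}

\begin{remark}
Together with Lemma~\ref{lem:av}, this gives $\max_yp^\omega_{0,t}(0,y)\le C^\omega t^{-d/2}$ whenever $\bar\nu_q<\infty$ for some $q\ge1$ with $q>d/2$. In contrast to \cite{MO16, BS22, ACSY26}, no positive moment is involved.
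\end{remark}

\subsection{Entropy estimates}
In this subsection $q=1$. Define
\[
 M_t:=\sum_x|x|\,u_t(x),\qquad H_t:=-\sum_xu_t(x)\ln u_t(x).
\]
The proof below follows the moment bound of Nash \cite{Na58}, see also \cite{Ba02}. T\'oth \cite{To18} combined that argument with an ergodic theorem for the environment process to treat unbounded stream tensors under an ellipticity assumption. Here Proposition~\ref{prop:nash} takes the place of ellipticity.

\begin{prop}\label{prop:ent}
Suppose that $\bar\mu+\bar\nu_1<\infty$, and let $G_t:=M_t+\int_t^{2t}\|\nabla u_s\|_1\,\md s$. Then, for all $t\ge1$,
\[
 G_t\le C^\omega\sqrt t\quad\prob\text{-a.s.}\qquad\text{and}\qquad\mean[G_t]\le C(d,\bar\mu,\bar\nu_1)\sqrt t .
\]
\end{prop}
\begin{proof}
Let $K_t:=\frac1t\int_0^t\sum_xu_s(x)\mu_s(x)\,\md s$. By Lemma~\ref{lem:av}, $\mean[K_t]\le\bar\mu$ and $\sup_{t\ge1}(K_t+N_t)<\infty$ a.s. Note that
\[
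 \int_0^t\sum_{E_d}\omega_s\hat u_s\,\md s=tK_t,\qquad\int_0^t\sum_{E_d}\omega_s^{-1}\hat u_s\,\md s=tN_t .
\]
The forward equation $\partial_su_s=\cL_su_s$ holds by passing to the limit in $B$. Since $K_t<\infty$, we may test it against bounded functions and sum by parts. Testing against $|x|\wedge R$ and letting $R\to\infty$ gives
\begin{equation}\label{eq:M}
 M_{t'}\le M_t+\int_t^{t'}\sum_{E_d}\omega_s|\nabla u_s|\,\md s,\qquad 0\le t\le t'.
\end{equation}
In particular $M_t\le tK_t<\infty$. Next,
\begin{equation}\label{eq:H}
 \frac d2\ln\frac t{N_t}-C\le H_t\le d\ln(1+M_t)+C.
\end{equation}
The upper bound expresses that $u_t$ has non-negative relative entropy with respect to the law proportional to $\exp(-|x|/(1+M_t))$, cf.\ \cite[Lemma 2.1]{DKS}. The lower bound follows from Jensen's inequality, $H_t\ge-\frac1{r-1}\ln\|u_t\|_r^r$, and from \eqref{eq:nash} with $r=1+2/d$, which is allowed for $q=1$.

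Let $\psi_\eps(z):=\int_0^z(1+\ln(z'+\eps))\,\md z'$. Since $(a-b)(\ln a-\ln b)\ge2(a-b)^2/(a+b)$, testing against $\psi_\eps'(u_s)$ gives
\[
 \sum_x\psi_\eps(u_t(x))-\sum_x\psi_\eps(u_{2t}(x))\ge2\int_t^{2t}\sum_{E_d}\omega_s\frac{|\nabla u_s|^2}{\hat u_s+2\eps}\,\md s .
\]
By monotone convergence as $\eps\downarrow0$, we get $\Delta_t:=H_{2t}-H_t\ge2\int_t^{2t}\cE^{(1)}_s(u_s)\,\md s$. So \eqref{eq:M} and the Cauchy--Schwarz inequality yield
\begin{equation}\label{eq:cs}
 M_{2t}\le M_t+(tK_{2t}\Delta_t)^{1/2},\qquad\int_t^{2t}\|\nabla u_s\|_1\,\md s\le(tN_{2t}\Delta_t)^{1/2}.
\end{equation}
Set $m(t):=(1+M_t)/\sqrt t$. By \eqref{eq:H} and \eqref{eq:cs},
\begin{equation}\label{eq:rec}
 m(2t)\le\frac{m(t)}{\sqrt2}+(K_{2t}\Delta_t)^{1/2},\qquad\Delta_t\le d\ln m(2t)+\frac d2\ln N_t+C .
\end{equation}
Hence $S_T:=\sup_{1\le t\le T}m(t)$, which lies in $[1,\infty)$, satisfies
\[
 S_T\le1+2K_2+S_T/\sqrt2+C^\omega(1+\ln S_T)^{1/2}.
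\]
It follows that $m(t)$, and then $\Delta_t$, are a.s.\ bounded on $[1,\infty)$. With \eqref{eq:cs} this proves the quenched bound.

By the Cauchy--Schwarz and Jensen inequalities, \eqref{eq:cs} and \eqref{eq:rec} remain true when every random quantity is replaced by its expectation. The same argument then gives the annealed bound.
\end{proof}

\subsection{Discrete space-derivatives}
As in \cite{DD05}, stationarity is used to turn energy estimates into estimates at a fixed time and place.

\begin{proof}[Proof of Theorem~\ref{thm:grad}]
By \eqref{eq:sym} it suffices to treat $x=0$ and $j=2$. Stationarity also shows that the sums in (ii) do not change if they are taken over the first variable instead.

(ii) We first note that the left-hand sides of \eqref{eq:sw} and \eqref{eq:su} are non-increasing in $t$. Indeed,
\[
 \sum_z\mean\bigl[|\nabla^2_e\,p_{0,t}(0,z)|^r\bigr]=\mean\bigl[\|\nabla^2_e\,p_{-t,0}(\cdot,0)\|_r^r\bigr],
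\]
and for $t'>t$ the function $\nabla^2_e\,p_{-t',0}(\cdot,0)$ is the image of $\nabla^2_e\,p_{-t,0}(\cdot,0)$ under the contraction $p_{-t',-t}$. The same applies to $\D^2_e$. It is therefore enough to bound averages over $[t,2t]$.

For $q\ge d/2$, \eqref{eq:energy} and \eqref{eq:nash} give
\begin{equation}\label{eq:E2}
 \frac1t\int_t^{2t}\cE_s(u_s)\,\md s\le\frac Ct\,(N_t/t)^{d/2}.
\end{equation}
Thus \eqref{eq:sw} follows from \eqref{eq:N}. For $r=1$, \eqref{eq:su} follows from Proposition~\ref{prop:ent} when $t\ge2$, and it is trivial when $t<2$.

Now let $1<r<2$, and set
\[
 \rho:=1+\frac{2q(r-1)}{2q-r},\qquad\alpha:=1-\frac r2-\frac r{2q}.
\]
The two conditions on $q$ say that $\rho-1\le2q/d$ and $\alpha\ge0$. In particular, \eqref{eq:nash} applies with exponent $\rho$. Since $(\rho-1)(1-\frac r{2q})=r-1$, we have the identity
\[
 |\nabla u_s|^r=\bigl(\omega_s|\nabla u_s|^2\hat u_s^{\,\rho-2}\bigr)^{r/2}\,\bigl(\omega_s^{-q}\hat u_s\bigr)^{r/(2q)}\,\bigl(\hat u_s^{\,\rho}\bigr)^\alpha .
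\]
By H\"older's inequality, \eqref{eq:energy} and \eqref{eq:nash},
\[
 \frac1t\int_t^{2t}\|\nabla u_s\|_r^r\,\md s\le C\,(N_{2t}/t)^{r/2}\,\|u_t\|_\rho^{\rho(1-r/(2q))}\le C\,(N_{2t}/t)^{(r+d(r-1))/2}.
\]
The last exponent is at most $q$, so \eqref{eq:N} gives \eqref{eq:su}.

(iii) By the Chapman--Kolmogorov equation,
\[
 \D^1_e\D^2_{e'}\,p_{0,2t}(0,y)=\sum_z\D^1_e\,p_{0,t}(0,z)\;\D^2_{e'}\,p_{t,2t}(z,y).
\]
The claim follows from the Cauchy--Schwarz inequality and \eqref{eq:sw}.

(i) Let $s\in[t,2t]$. We use the Chapman--Kolmogorov equation at time $3t-s$ and Jensen's inequality, and then shift the term indexed by $z$ by $(3t-s,z)$. This gives
\begin{align*}
 \mean\bigl[|\D^2_e\,p_{0,3t}(0,y)|^r\bigr]
 &\le\sum_z\mean\bigl[p_{0,3t-s}(0,z)\,|\D^2_e\,p_{3t-s,3t}(z,y)|^r\bigr]\\
 &=\mean\Bigl[\sum_zv_{3t-s}(-z)\,|\D^2_e\,p_{0,s}(0,y-z)|^r\Bigr]\\
 &\le\mean\bigl[\|v_t\|_{2/(2-r)}\,\cE_s(u_s)^{r/2}\bigr].
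\end{align*}
As $q\ge rd/2>rd/4$, Proposition~\ref{prop:nash} gives $\|v_t\|_{2/(2-r)}\le C(\tilde N_t/t)^{rd/4}$, also for $r=2$. We average over $s$ and use Jensen's inequality and \eqref{eq:E2} to obtain
\[
 \mean\bigl[|\D^2_e\,p_{0,3t}(0,y)|^r\bigr]\le C\,t^{-r(d+1)/2}\,\mean\bigl[(\tilde N_tN_t)^{rd/4}\bigr].
\]
The last expectation is bounded by the Cauchy--Schwarz inequality and \eqref{eq:N}. This proves \eqref{eq:pw}.

For \eqref{eq:pu}, define $\rho>r$ by $\frac1\rho=\frac1r-\frac1{2q}$. The two conditions on $q$ now say that $q\ge\rho d/2$ and $\rho\le2$. By H\"older's inequality,
\[
 \mean\bigl[|\nabla^2_e\,p_{0,t}(0,y)|^r\bigr]^{1/r}\le\bar\nu_q^{\,1/(2q)}\,\mean\bigl[|\D^2_e\,p_{0,t}(0,y)|^\rho\bigr]^{1/\rho},
\]
and \eqref{eq:pw} applies with exponent $\rho$.
\end{proof}

\section{Quenched FCLT and local limit theorems}\label{sec:clt}
Throughout this section $\prob$ is ergodic and $\bar\mu+\bar\nu_1<\infty$. Apply Proposition~\ref{prop:nash} with $q=1$ and $r=1+2/d$, together with Lemma~\ref{lem:av} and H\"older's inequality. For a.e.\ $\omega$, all $t\ge1$ and all $F\colon\Z^d\to[0,1]$ we get
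\begin{equation}\label{eq:spread}
 \sum_xu_t(x)F(x)\le C^\omega\Bigl(t^{-d/2}\sum_xF(x)\Bigr)^{2/(d+2)} .
\end{equation}
This compares the walk started at the origin with the walk started from the counting measure. To the latter we can apply the forward-backward martingale decomposition of Lyons and Zheng \cite{LZ88}. Write $\osc_IX:=\sup_{s,s'\in I}|X_s-X_{s'}|$.

\begin{lemma}\label{lem:osc}
There is $c=c(d)>0$ such that, for $\prob$-a.e.\ $\omega$, all $t\ge1$, all closed intervals $I\subset[t,2t]$ and all $a,b>0$,
\[
 \Prob^\omega_{0,0}\Bigl[\osc_IX\ge a,\ \int_I\mu_s(X_s)\,\md s\le b\Bigr]\le C^\omega\exp\Bigl(-\frac{c\,a^2}{a+b}\Bigr).
\]
\end{lemma}
\begin{proof}
Call the event $G$, and let $B:=\{x:|x|\le\lambda\sqrt t\}$ with $\lambda\ge1$. On paths over $[t,2t]$ consider the measure
\[
 Q:=\sum_{x\in B}\Prob^\omega_{t,x}[\;\cdot\;,\,X_{2t}\in B].
\]
The density of a path with respect to Lebesgue measure on its jump times is $\exp(-\int_t^{2t}\mu_s(X_s)\,\md s)$ times the product of the conductances used at the jumps. This expression is invariant under time reversal. Hence the image of $Q$ under $\tilde X_s:=X_{(-s)-}$ is $\sum_{y\in B}\Prob^{\tilde\omega}_{-2t,y}[\;\cdot\;,\,X_{-t}\in B]$.

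Let $V_s(x):=\sum_{z\sim0}\omega_s(x,x+z)\,z$ be the local drift. The processes
\[
 W_s:=X_s-\int_t^sV_h(X_h)\,\md h,\qquad\tilde W_s:=\tilde X_s-\int_{-2t}^sV_{-h}(\tilde X_h)\,\md h
\]
are local martingales for the forward and the backward walk, respectively. The drift terms cancel in the identity
\[
 2(X_{s'}-X_s)=(W_{s'}-W_s)-(\tilde W_{-s}-\tilde W_{-s'}),
\]
which holds whenever $s,s'$ are not jump times. So on $G$ some coordinate of $W$ on $I$, or of $\tilde W$ on $-I$, moves by at least $a/(2d)$ from its value at the start of that interval. Each coordinate has jumps of size one, and on $G$ its predictable quadratic variation over that interval is at most $b$. Bernstein's inequality for martingales \cite[Appendix B]{SW86} gives
\[
 Q[G]\le C\,|B|\,\exp\bigl(-ca^2/(a+b)\bigr).
\]
By Proposition~\ref{prop:ent}, the $\Prob^\omega_{0,0}$-probability that $X_t\notin B$ or $X_{2t}\notin B$ is at most $C^\omega/\lambda$. The Markov property and \eqref{eq:spread} now yield
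\[
 \Prob^\omega_{0,0}[G]\le C^\omega\Bigl(\lambda^{-1}+\lambda^d\exp\bigl(-ca^2/(a+b)\bigr)\Bigr).
\]
Choose $\lambda$ so that the two terms are equal.
\end{proof}

\begin{prop}\label{prop:tight}
For $\prob$-a.e.\ $\omega$, the sequence $(X^{(n)})$ is tight under $\Prob^\omega_{0,0}$, and all its limit points are continuous.
\end{prop}
\begin{proof}
We first treat small times. Let $G_b$ be the event that $\int_0^t\mu_s(X_s)\,\md s\le bt$ for all $t\ge1$. By \eqref{eq:birkhoff}, $\Prob^\omega_{0,0}[G_b]\to1$ as $b\to\infty$. For $\lambda\ge1$ and $0\le j<k$, apply Lemma~\ref{lem:osc} to $I=[2^j,2^{j+1}]$ with $a=\lambda2^{(k-j)/4}2^{j/2}$. These values of $a$ sum to less than $6\lambda2^{k/2}$, so
\[
 \Prob^\omega_{0,0}\bigl[G_b,\ \osc_{[1,2^k]}X\ge6\lambda2^{k/2}\bigr]\le C^\omega\sum_{i\ge1}\exp\Bigl(-\frac{c\,\lambda2^{i/4}}{1+2b}\Bigr).
\]
Thus the variables $t^{-1/2}\sup_{s\le t}|X_s|$, $t\ge1$, are tight. Consequently, for every $\alpha>0$,
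\[
 \lim_{\eps\downarrow0}\limsup_{n\to\infty}\Prob^\omega_{0,0}\bigl[\osc_{[0,\eps]}X^{(n)}\ge\alpha\bigr]=0 .
\]
Next fix $t>0$ and divide $[t,2t]$ into $J$ intervals $I_1,\dots,I_J$ of equal length. By \eqref{eq:birkhoff}, a.s.\ for large $n$, the integral of $\mu_s(X_s)$ over each $n^2I_i$ is at most $2\bar\mu tn^2/J$. Lemma~\ref{lem:osc} gives
\[
 \limsup_{n\to\infty}\Prob^\omega_{0,0}\Bigl[\max_{i\le J}\osc_{I_i}X^{(n)}\ge\alpha\Bigr]\le C^\omega J\exp\Bigl(-\frac{c\,\alpha^2J}{2\bar\mu t}\Bigr),
\]
which vanishes as $J\to\infty$. Any interval $[\eps,T]$ is covered by finitely many intervals of the form $[t,2t]$. So the last two displays control the modulus of continuity of $X^{(n)}$ on $[0,T]$.
\end{proof}

To identify the limit we use the corrector. In view of \eqref{eq:spread}, it only has to be sublinear on average. The following statement is essentially contained in \cite{ACDS18}. A proof under our hypotheses is given in Appendix~\ref{app:corr}.

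\begin{prop}\label{prop:corr}
There are a random function $\chi\colon\R\times\Z^d\to\R^d$ with $\chi(0,0)=0$ and a deterministic, non-degenerate $\Sigma^2$ such that the following hold for $\prob$-a.e.\ $\omega$.
\begin{enumerate}[(i)]
\item Let $Z^{(n)}_t:=n^{-1}\chi(tn^2,X_{tn^2})$. Under $\Prob^\omega_{0,0}$, the process $X^{(n)}+Z^{(n)}$ converges in law to a Brownian motion with covariance matrix $\Sigma^2$.
\item For all $T,R\ge1$ there are $c_n\in\R^d$ such that
\[
 \lim_{n\to\infty}\int_0^Tn^{-d}\sum_{|x|\le Rn}\bigl|n^{-1}\chi(tn^2,x)-c_n\bigr|\,\md t=0 .
\]
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:qip}]
(i) Fix $0<\eps<1\le T$. For $t\in[\eps,T]$ and large $n$, Proposition~\ref{prop:ent} and \eqref{eq:spread} give
\[
 \Mean^\omega_{0,0}\bigl[|Z^{(n)}_t-c_n|\wedge1\bigr]\le\frac{C^\omega\sqrt T}R+C^\omega\Bigl((\eps n^2)^{-d/2}\!\sum_{|x|\le Rn}\bigl|n^{-1}\chi(tn^2,x)-c_n\bigr|\Bigr)^{\frac2{d+2}}.
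\]
Integrate in $t$, use Jensen's inequality and Proposition~\ref{prop:corr}(ii), and eliminate $c_n$ by the triangle inequality. As $R$ is arbitrary, we obtain
\[
 \lim_{n\to\infty}\Mean^\omega_{0,0}\Bigl[\int_\eps^T\!\!\int_\eps^T|Z^{(n)}_t-Z^{(n)}_s|\wedge1\;\md s\,\md t\Bigr]=0 .
\]
By Propositions~\ref{prop:tight} and \ref{prop:corr}(i), the sequence $(Z^{(n)})$ is tight, and its limit points are continuous and start at $0$. The last display shows that they are constant on every $[\eps,T]$, so they vanish. Hence $X^{(n)}$ has the same limit as $X^{(n)}+Z^{(n)}$.

(ii) The functions $U_t(x):=t^{d/2}u_t(\lfloor\sqrt t\,x\rfloor)$ are probability densities on $\R^d$. By (i), the corresponding laws converge weakly to $k_1(x)\,\md x$. By \eqref{eq:nash} and Lemma~\ref{lem:av}, the family $(U_t)_{t\ge1}$ is bounded in $L^{1+2/d}(\R^d)$.

Fix $1<r<1+2/d$ and $\eps\in(0,\frac12)$. By Proposition~\ref{prop:ent}, for each $t\ge2$ there is $s=s(t)\in[(1-\eps)t,t]$ with $\sqrt s\,\|\nabla u_s\|_1\le C^\omega/\eps$. The functions $U_{s(t)}$ are tight and bounded in $BV(\R^d)$, hence precompact in $L^1$. So $U_{s(t)}\to k_1$ in $L^1$, and by interpolation in $L^r$. Since $\|u_t\|_r\le\|u_{s(t)}\|_r$,
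\[
 \limsup_{t\to\infty}\|U_t\|_{L^r}\le(1-\eps)^{-d/2}\|k_1\|_{L^r}.
\]
Here $\eps$ is arbitrary, and $U_t\to k_1$ weakly in $L^r$. By uniform convexity the convergence is strong in $L^r$. By Scheff\'e's lemma it holds in $L^1$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:llt}]
Optimality is shown in Section~\ref{sec:opt}. Below, $k_t$ is restricted to $\Z^d$, $t\ge1$, and all error terms are uniform in $y$.

(i) Let $\delta_t:=t^{d/2}\|u_t-k_t\|_2^2$. By the Cauchy--Schwarz inequality and \eqref{eq:nash} with exponent $3$,
\[
 \delta_t\le\|u_t-k_t\|_1^{1/2}\bigl(t^d\|u_t-k_t\|_3^3\bigr)^{1/2}\le C\,\|u_t-k_t\|_1^{1/2}(1+N_t)^{d/2}.
\]
The norm $\|u_t-k_t\|_1$ is bounded, and it tends to zero a.s.\ by Theorem~\ref{thm:qip}(ii). Since $rd/2\le q$, the family $(1+N_t)^{rd/2}$ is uniformly integrable. Hence
\begin{equation}\label{eq:delta}
 \lim_{t\to\infty}\mean[\delta_t^{\,r}]=0 .
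\end{equation}
The same holds with $v_t$ in place of $u_t$. Indeed, $\mean[v_t(x)]=\mean[u_t(-x)]$, so $\tilde\omega$ has the same covariance matrix as $\omega$. Now
\[
 p_{0,2t}(0,y)=\sum_zu_t(z)\,v'_t(z-y),\qquad v'_t:=v_t\circ\tau_{2t,y}.
\]
This differs from $\sum_zk_t(z)k_t(z-y)=k_{2t}(y)+o(t^{-d/2})$ by at most
\[
 \|u_t-k_t\|_2\,\|v'_t\|_2+\|k_t\|_2\,\|v'_t-k_t\|_2 .
\]
By \eqref{eq:delta}, stationarity and the Cauchy--Schwarz inequality, the $L^r(\prob)$-norm of this error is $o(t^{-d/2})$.

(ii) Let $w(z):=\nabla^2_e\,p_{t,2t}(z,y)$, so that $\nabla^2_e\,p_{0,2t}(0,y)=\sum_zu_t(z)w(z)$. By stationarity and summation by parts,
\[
 \mean\Bigl[\sum_zk_t(z)w(z)\Bigr]=\sum_x\mean[u_t(x)]\,\nabla_ek_t(y-x)=\partial_ek_{2t}(y)+o(t^{-(d+1)/2}),
\]
where we used $\mean[\|u_t-k_t\|_1]\to0$. It remains to bound $Y:=t^{(d+1)/2}\sum_z(u_t-k_t)(z)\,w(z)$.

Put $a:=\omega_{2t}(y,y+e)$. By \eqref{eq:sw}, $\mean[a\|w\|_2^2]\le Ct^{-(d+2)/2}$. Together with \eqref{eq:delta} for $r=1$, this gives $\mean[\sqrt a\,|Y|]\to0$. Moreover, $\sqrt a\,Y$ is bounded in $L^{(d+1)/d}(\prob)$. For the term containing $u_t$ this is \eqref{eq:pw}, which applies because $q\ge(d+1)/2$. For the term containing $k_t$ it follows from $\|k_t\|_2\le Ct^{-d/4}$ and the bound on $\mean[a\|w\|_2^2]$. Thus, for every $\eta>0$, H\"older's inequality yields
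\[
 \mean[|Y|]\le\eta^{-1/2}\mean[\sqrt a\,|Y|]+C\,\mean\bigl[a^{-(d+1)/2}\,\mathbf 1_{\{a<\eta\}}\bigr]^{1/(d+1)} .
\]
The law of $a$ does not depend on $t$ or $y$. Let $t\to\infty$ and then $\eta\downarrow0$.
\end{proof}

\section{Optimality of the moment conditions}\label{sec:opt}
There are two obstructions. The familiar static traps account for the conditions on $q$ that involve $d$. The condition $q\ge r/(2-r)$ and Theorem~\ref{thm:opt}(ii) come from a time-dependent example, in which two neighbouring starting points are quickly driven far apart.

\subsection{Traps}\label{subsec:traps}
Let $\gamma>q$, and let $(\xi_x)_{x\in\Z^d}$ be i.i.d.\ with $\prob[\xi_x\le\eps]=\eps^\gamma$ for $\eps\in(0,1]$. Set $\omega_t(x,y):=\xi_x\wedge\xi_y$. This law is ergodic, and $\bar\mu+\bar\nu_q<\infty$. For $t\ge1$, the event
\[
 \bigl\{(16dt)^{-1}\le\xi_0\le(8dt)^{-1},\ \xi_e\ge\tfrac12\bigr\}
\]
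has probability at least $ct^{-\gamma}$. On it we have $\omega_0(0,e)\ge c/t$, $p_{0,t}(0,0)\ge\frac34$ and $p_{0,t}(e,0)=p_{0,t}(0,e)\le\frac14$. Hence $|\nabla^j_e\,p_{0,t}(0,0)|\ge\frac12$ and $\nabla^1_e\nabla^2_e\,p_{0,t}(0,0)\ge\frac14$ on this event. It follows that, at the point $(0,0)$,
\begin{equation}\label{eq:trap}
 \begin{aligned}
 \mean[p_{0,t}^{\,r}]&\ge ct^{-\gamma},&\qquad\mean[|\nabla^j_e\,p_{0,t}|^r]&\ge ct^{-\gamma},\\
 \mean[|\D^j_e\,p_{0,t}|^r]&\ge ct^{-\gamma-r/2},&\mean[|\D^1_e\D^2_e\,p_{0,t}|]&\ge ct^{-\gamma-1}.
 \end{aligned}
\end{equation}
A static heat kernel is symmetric and positive semidefinite, so $\nabla^1_e\nabla^2_e\,p_{0,t}(0,0)\ge0$ for every $\omega$. Therefore
\begin{equation}\label{eq:trap2}
 -\nabla^2_e\,\bar p_{0,t}(0,0)=\tfrac12\mean\bigl[\nabla^1_e\nabla^2_e\,p_{0,t}(0,0)\bigr]\ge ct^{-\gamma}.
\end{equation}
Taking $\gamma$ close to $q$ in \eqref{eq:trap} and \eqref{eq:trap2} proves the last assertion of Theorem~\ref{thm:llt}.

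\subsection{Pulses}
Let $L_n\ge8$, $n\ge1$, be increasing integers, and let $\eps_n\in[1/L_n,1)$ be strictly decreasing. We first take $d=1$, and we drop the index $n$ when it is clear.

A \emph{block of type $n$} is a time interval of length $10L^2$, together with an offset $\zeta$ chosen uniformly in $\{0,\dots,L-1\}$. It contains two \emph{pulses}. These are time intervals of length $L/\eps\le L^2$ which begin $3L^2$ and $5L^2$ time units after the start of the block. During a pulse, the edges $\{x,x+1\}$ with $x\in\zeta+L\Z$ have conductance $\eps$, and all other edges have conductance $\eps L\ge1$. Outside the pulses all conductances equal $1$.

We concatenate i.i.d.\ blocks, choosing type $n$ with probability proportional to $2^{-n}L_n^{-2}$, and take the time-stationary version. Then time $0$ lies in a block of type $n$ with probability $2^{-n}$, and it is uniformly placed in that block. The law is invariant under space shifts. It is ergodic, because the time shift is a factor of a suspension flow over a Bernoulli shift.

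For $d\ge2$, give the edge $\{x,x+e_1\}$ the one-dimensional conductance of $\{x_1,x_1+1\}$, and give all other edges conductance $1$. The coordinates of $X$ are then independent.

Time $0$ lies in a pulse of type $n$ with probability $2^{-n}/(5\eps_nL_n)$. Hence $\bar\mu<\infty$, and
\[
 \pi_n:=\prob[\omega_0(0,e_1)=\eps_n]=\frac{2^{-n}}{5\,\eps_nL_n^2}.
\]
Let $t_n:=2L_n^2$. Let $G_n$ be the event that time $0$ lies in the middle third of the first pulse of a block of type $n$ with $\zeta=0$. Then $\prob[G_n]=\pi_n/6$. On $G_n$, time $t_n$ lies in the middle third of the second pulse.

\begin{lemma}\label{lem:pulse}
Let $\Xi_n:=\nabla^1_{e_1}\nabla^2_{e_1}\,p_{0,t_n}(0,0)$. Then $\Xi_n\ge0$ on $\{\omega_0(0,e_1)=\eps_n\}$. There is $c=c(d)>0$ such that, on $G_n$,
\[
 \Xi_n\ge cL_n^{-d}\qquad\text{and}\qquad\nabla^1_{e_1}\,p_{0,t_n}(0,y)\ge cL_n^{-d}\quad\text{for all }y\in\{1,\dots,L_n\}^d .
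\]
\end{lemma}
\begin{proof}
Each of the last $d-1$ coordinates contributes a factor of at least $c/L$, so we may assume $d=1$. If $\omega_0(0,1)=\eps_n$, then $[0,t_n]$ lies in a single block with $\zeta=0$. In that block the environment is symmetric under $x\mapsto1-x$. So $h_s(y):=p_{0,s}(1,y)-p_{0,s}(0,y)$ satisfies $h_s(0)=-h_s(1)$. By the forward equation, $h_s$ restricted to $\{1,2,\dots\}$ is the law of the walk on this half-line, started at $1$ and killed at rate $2\omega_s(0,1)$ while at $1$. In particular $\Xi_n=2h_{t_n}(1)\ge0$.

It remains to show that $h_{t_n}\ge c/L$ on $\{1,\dots,L\}$ when $G_n$ occurs. For a lower bound we also kill the walk when it jumps from $L$ to $L+1$. Let $J:=[L/4,3L/4]\cap\Z$.

During a pulse, the walk is a reflected simple random walk on $\{1,\dots,L\}$ with rate $\eps L$ per edge, killed at rate at most $2\eps$ at the endpoints. Run it for a time $s$ with $\eps Ls\in[L^2/3,L^2]$. Without killing, it ends in $J$ with probability at least $c$, from any starting point. Its expected time at the endpoints is at most $C\int_0^{L/\eps}(\eps Ls')^{-1/2}\,\md s'\le C/\eps$. By Markov's inequality, with probability at least $c/2$ it ends in $J$ after spending at most $C'/\eps$ time units at the endpoints. So the killed walk is alive and in $J$ at time $s$ with probability at least $c'>0$.

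This shows that $h$ gives mass at least $c'$ to $J$ at the end of the first pulse. The gap between the pulses has length between $L^2$ and $2L^2$. Over such a time, simple random walk killed on $\{1,L\}$ has transition probabilities at least $c/L$ on $J\times J$. Hence $h\ge c/L$ on $J$ when the second pulse begins. The kernel of the killed walk during a pulse is symmetric. So the previous paragraph, applied with starting point $y$, gives $h_{t_n}(y)\ge c/L$ for every $y\in\{1,\dots,L\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:opt}]
In the pulse environment, Lemma~\ref{lem:pulse} shows that either of \eqref{eq:pu} and \eqref{eq:su}, for a given $r\ge1$, implies
\begin{equation}\label{eq:nec}
 \sup_n\,\pi_nL_n^r<\infty .
\end{equation}

(i) If $q$ violates one of the conditions involving $d$, the claim follows from \eqref{eq:trap} with $\gamma$ close to $q$. Otherwise $1\le q<r/(2-r)$, that is, $r>2q/(q+1)$. Take $L_n:=2^{n^2+3}$ and $\eps_n:=L_n^{-2/(q+1)}$. Then $\pi_n\eps_n^{-q}=2^{-n}/5$, so $\bar\nu_q<\infty$. On the other hand, $\pi_nL_n^r=2^{-n}L_n^{r-2q/(q+1)}/5\to\infty$, which contradicts \eqref{eq:nec}.

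(ii) We may assume $\Psi(z)\ge z^d$. Take $\eps_n:=4^{-n^2}$ and $L_0:=1$. Choose $L_n$ inductively so large that
\[
 \pi_n\Psi(1/\eps_n)\le2^{-n}\qquad\text{and}\qquad\pi_n\le2^{-n}L_{n-1}^{-d-2}.
\]
Then $\mean[\Psi(1/\omega_0(0,e))]<\infty$, and in particular \eqref{eq:mixed} holds. Since $\pi_nL_n^2=2^{-n}/(5\eps_n)\to\infty$, \eqref{eq:nec} fails for all $r\ge2$.

By stationarity, $\nabla^2_{-e_1}\nabla^2_{e_1}\bar p_{0,t_n}(0,0)=\mean[\Xi_n]$. Let $n\ge2$, $a:=\omega_0(0,e_1)$ and $b:=\omega_{t_n}(0,e_1)$. We split the expectation into three parts.
\begin{itemize}
\item The event $\{a=b=\eps_n\}$ contains $G_n$. By Lemma~\ref{lem:pulse} it contributes at least $c\,\pi_nL_n^{-d}$.
\item The event $\{a\wedge b<\eps_n\}$ has probability at most $2\sum_{m>n}\pi_m\le2L_n^{-d-2}$, and $|\Xi_n|\le2$.
\item On the remaining event, $\sqrt{ab}\ge\sqrt{\eps_n\eps_{n-1}}=2^{2n-1}\eps_n$. By \eqref{eq:mixed} it contributes at most $C4^{-n}\eps_n^{-1}L_n^{-d-2}$ in absolute value.
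\end{itemize}
Altogether, $L_n^{d+2}\mean[\Xi_n]\ge(c\,2^{-n}-C4^{-n})\,\eps_n^{-1}-4\to\infty$.
\end{proof}

\appendix
\section{The corrector}\label{app:corr}
\begin{proof}[Proof of Proposition~\ref{prop:corr}]
\emph{Step 1: construction.} We use a regularisation in the spirit of \cite{ACDS18}. In this step $|\cdot|$ is the Euclidean norm. For $1\le i\le d$ and $K\ge1$ set
\[
 \sd_i\varphi:=\varphi\circ\tau_{0,e_i}-\varphi,\qquad\sd_i^*\varphi:=\varphi\circ\tau_{0,-e_i}-\varphi,\qquad a_i:=\omega_0(0,e_i),\qquad a_i^K:=a_i\wedge K .
\]
Let $\sd_0$ be the skew-adjoint generator of the time shifts on $L^2(\prob)$. The operator $\sum_i\sd_i^*a_i^K\sd_i$ is bounded, symmetric and non-negative. Hence there is an $\R^d$-valued $\varphi_K$ in the domain of $\sd_0$ with
\[
 \sd_0\varphi_K=K^{-1}\varphi_K+\sum_i\sd_i^*(a_i^Kg_i^K),\qquad g_i^K:=e_i+\sd_i\varphi_K .
\]
Testing against $\varphi_K$ gives
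\[
 2K^{-1}\mean[|\varphi_K|^2]+\sum_i\mean\bigl[a_i^K|g_i^K|^2\bigr]\le\sum_i\mean[a_i].
\]
So $K^{-1}\varphi_K\to0$ in $L^2(\prob)$. Along a subsequence, $(a_i^K)^{1/2}g_i^K$ converges weakly in $L^2(\prob)$, and we write the limit as $a_i^{1/2}g_i$. Since $(a_i^K)^{\pm1/2}\to a_i^{\pm1/2}$ in $L^2(\prob)$, we have, weakly in $L^1(\prob)$,
\[
 g_i^K\to g_i,\qquad\sd_0\varphi_K\to g_0:=\sum_i\sd_i^*(a_ig_i).
\]
In particular $\mean[g_i]=e_i$. Let $\chi(0,x)$ be the weak limit of $\varphi_K\circ\tau_{0,x}-\varphi_K$, and set
\[
 \chi(t,x):=\chi(0,x)+\int_0^tg_0\circ\tau_{s,x}\,\md s .
\]
Then $\chi(t,x)$ is the weak limit of $\varphi_K\circ\tau_{t,x}-\varphi_K$. Therefore, a.s., the function $\Phi(t,x):=x+\chi(t,x)$ satisfies, for all $x$ and a.e.\ $t$,
\begin{equation}\label{eq:harm}
 \nabla_{e_i}\Phi(t,x)=g_i\circ\tau_{t,x},\qquad\partial_t\Phi+\cL_t\Phi=0 .
\end{equation}

\emph{Step 2: proof of (i).} By \eqref{eq:harm}, $\Phi(t,X_t)$ is the compensated sum of its jumps. For an even function $F\ge0$ on $\R^d$, the compensator of the sum of $F$ over these jumps up to time $t$ is
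\[
 \int_0^t\sum_i\Bigl(\bigl(a_iF(g_i)\bigr)(\tau_{s,X_s}\omega)+\bigl(a_iF(g_i)\bigr)(\tau_{s,X_s-e_i}\omega)\Bigr)\,\md s .
\]
Take $F(z)=(\xi\cdot z)^2$ and use \eqref{eq:birkhoff}. This shows that $X^{(n)}+Z^{(n)}$ is a locally square integrable martingale whose predictable covariation at time $t$ converges a.s.\ to $t\Sigma^2$, where
\[
 \Sigma^2:=2\sum_i\mean[a_i\,g_i\otimes g_i].
\]
Taking $F(z)=|z|^2\mathbf 1_{\{|z|>\lambda\}}$ with $\lambda\to\infty$ gives the Lindeberg condition. So (i) follows from the martingale FCLT \cite[Section VIII.3]{JS03}. The matrix $\Sigma^2$ is non-degenerate, because $\xi_i^2=\mean[\xi\cdot g_i]^2\le\mean[a_i^{-1}]\,\mean[a_i(\xi\cdot g_i)^2]$.

\emph{Step 3: proof of (ii).} Let $f\in L^1(\prob)$. We apply Tempelman's ergodic theorem \cite[Chapter 6]{Kr85} to $f_+$ and $f_-$ on parabolically scaled boxes, and approximate by step functions. This shows that, a.s., for every $\psi\in C_c(\R^d)$,
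\begin{equation}\label{eq:erg}
 \int_0^tn^{-d}\sum_z\psi(z/n)\,f(\tau_{sn^2,y+z}\omega)\,\md s\;\longrightarrow\;t\,\mean[f]\int\psi ,
\end{equation}
uniformly in $t\le T$ and $|y|\le Rn$.

Let $\eta$ be a smooth probability density supported in $\{|x|\le\delta\}$, where $\delta<1$. Set
\[
 \eta_n(z):=\frac{\eta(z/n)}{\sum_{z'}\eta(z'/n)},\qquad\chi_n(t,y):=n^{-1}\sum_z\eta_n(z)\,\chi(tn^2,y+z).
\]
Summing gradients along paths of length at most $\delta n$, and applying \eqref{eq:erg} to $|g_i-e_i|$, we get
\begin{equation}\label{eq:moll}
 \limsup_{n\to\infty}\int_0^Tn^{-d}\sum_{|y|\le Rn}\bigl|n^{-1}\chi(tn^2,y)-\chi_n(t,y)\bigr|\,\md t\le C\delta,
\end{equation}
with $C$ independent of $\delta$. Next, by \eqref{eq:harm} and summation by parts,
\begin{align*}
 \chi_n(t,y)-\chi_n(0,y)&=\int_0^t\sum_{i,z}n\nabla_{e_i}\eta_n(z)\,(a_ig_i)(\tau_{sn^2,y+z}\omega)\,\md s,\\
 n\int_0^1\nabla_{e_i}\chi_n(s,y)\,\md s&=\int_0^1\sum_z\eta_n(z)\,(g_i-e_i)(\tau_{sn^2,y+z}\omega)\,\md s .
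\end{align*}
Note that $n^{d+1}\nabla_{e_i}\eta_n(z)-\partial_i\eta(z/n)\to0$ uniformly in $z$. Since $\int\partial_i\eta=0$ and $\mean[g_i]=e_i$, both right-hand sides tend to zero by \eqref{eq:erg}, uniformly in $t\le T$ and $|y|\le Rn$. Sum the second line along a shortest path from $0$ to $y$ and combine it with the first. We obtain
\[
 \sup_{t\le T,\ |y|\le Rn}|\chi_n(t,y)-\chi_n(0,0)|\to0 .
\]
So \eqref{eq:moll} remains true with the constant $\chi_n(0,0)$ in place of $\chi_n(t,y)$. Choose $c_n$ to minimise the integral in (ii). Since $\delta$ is arbitrary, (ii) follows.
\end{proof}

\end{document}
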